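\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\Ent}{\mathrm{Ent}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Symplectic Hypergeometric Groups]{Arithmeticity of Symplectic Hypergeometric Groups with Arbitrary Leading Coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a symplectic hypergeometric group is arithmetic if and only if it contains an element whose largest eigenvalues are a non-real pair with irrational angle. We deduce explicit inequalities on the defining polynomials $f,g$ which force arithmeticity, and which are sharp up to a constant factor. For each degree and each leading coefficient $c$ of $f-g$, only finitely many of the groups are thin. For random polynomials of height $H$, the groups pass from arithmetic to thin at $|c|=H^{2/3}$.
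\end{abstract}
\maketitle

\section{Introduction}

Let $f,g\in\Z[X]$ be monic and coprime of even degree $n\geq4$, with companion matrices $A,B$. By a theorem of Levelt (see \cite{BH}), the group $\Gamma=\Gamma(f,g)$ generated by $A$ and $B$ is the monodromy group of a hypergeometric equation of type ${}_nF_{n-1}$. We assume throughout that $f$ and $g$ are reciprocal, with $f(0)=g(0)=1$, and are not both polynomials in $X^k$ for some $k\geq2$. Beukers and Heckman \cite{BH} showed that $\Gamma$ is then a Zariski dense subgroup of an integral symplectic group $\Sp_\Omega(\Z)$. The element $C=A^{-1}B$ is a transvection. One calls $\Gamma$ \emph{arithmetic} if it has finite index in $\Sp_\Omega(\Z)$, and \emph{thin} otherwise.

Sarnak \cite{Sa} asked which pairs $f,g$ give arithmetic groups. Singh and Venkataramana \cite{SV} proved that $\Gamma$ is arithmetic if the leading coefficient of $f-g$ is at most $2$ in absolute value. Brav and Thomas \cite{BT} found thin groups in degree $4$. The cyclotomic pairs of degrees $4$ and $6$ have since been treated case by case \cite{Si,BDSS,BDN1,BDN2,RTTW}, and Sahu \cite{Sah} has extended some of the arithmetic cases to infinite families. These proofs of arithmeticity exhibit an exact relation in the group. In fact Bajpai, Dona and Nitsche \cite{BDN1} deduced from \cite{SV} that $\Gamma$ is arithmetic exactly when it contains two commuting transvections with different directions. Such a pair is usually found by a computer search. We show here that \emph{inequalities} force its existence, whatever the leading coefficient.

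Write
\[f=X^n+f_1X^{n-1}+f_2X^{n-2}+\cdots,\qquad h=f-g=cX^{n-1}+c'X^{n-2}+\cdots.\]
If $c=0$, then $C$ commutes with $ACA^{-1}$ and $\Gamma$ is arithmetic. So let $c\neq0$, and put $\mu=(c'-cf_1)/c^2$. For $t\in\Z$, the pair $(f-th,g-th)$ has companion matrices $AC^t,BC^t$. It has the same $\Gamma$ and the same $h$, and $\mu$ is replaced by $\mu+t$. We may therefore assume that $|\mu|\leq1/2$, in which case we call the pair \emph{reduced}.

\begin{theorem}\label{main}
Let $(f,g)$ be a reduced pair of degree $n\geq4$.
\begin{enumerate}
\item[(a)] If $h$ has a root of absolute value greater than $|c|$, then $\Gamma$ is arithmetic.
\item[(b)] There is a constant $K=K(n)$ such that if $f$ has a root of absolute value greater than $K|c|$, then $\Gamma$ is arithmetic.
\item[(c)] For $\delta>0$ there is $\e=\e(n,\delta)>0$ with the following property. Suppose that $\delta\leq|\mu|\leq\frac12-\delta$, and that all roots of $h$ and all but one of the roots of $f$ have absolute value at most $\e|c|$. Then $\Gamma$ is thin, and is free on $A,B$.
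\end{enumerate}
\end{theorem}

By (a) and (b), the theorem of \cite{SV} holds for every leading coefficient, up to finitely many exceptions in each degree.

\begin{corollary}\label{finite}
For given $n$ and $c$, only finitely many of the groups $\Gamma(f,g)$ are thin.
\end{corollary}

\begin{corollary}\label{threshold}
Fix $n$, and let $c=c(H)$ be an integer with $1\leq|c|\leq H$. Choose the free coefficients of $f$, and those of $h$ other than $c$, independently and uniformly from the integers in $[-H,H]$. As $H\to\infty$, the probability that $\Gamma(f,g)$ is arithmetic tends to $1$ if $|c|H^{-2/3}\to0$, and to $0$ if $|c|H^{-2/3}\to\infty$.
\end{corollary}

Parts (a) and (b) come from a necessary and sufficient condition which applies to all pairs, and to many other groups. Let $\Gamma\subset\Sp_\Omega(\Z)$ be Zariski dense and contain a transvection with direction $v$. Its \emph{limit set} $\Lambda$ is the closure in $\PP(\R^n)$ of the orbit of the line $\R v$. This is the unique minimal closed invariant set. Call a matrix \emph{spiral} if its eigenvalues of largest absolute value are two simple eigenvalues $\lambda,\bar\lambda$, and $\lambda/\bar\lambda$ is not a root of unity.

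\begin{theorem}\label{criterion}
Let $n\geq4$, and let $\Gamma\subset\Sp_\Omega(\Z)$ be a finitely generated Zariski dense subgroup containing a transvection with direction $v$. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ has finite index in $\Sp_\Omega(\Z)$.
\item $\Gamma$ contains a spiral element.
\item $\Lambda=\PP(\R^n)$.
\item $\Lambda$ contains a line, other than $\R v$, which is $\Omega$-orthogonal to $v$.
\end{enumerate}
\end{theorem}

Dey and Hurtado \cite[Question 1.1]{DH} ask whether a finitely generated Zariski dense discrete subgroup of a higher rank simple group must be a lattice if its limit set is full. Theorem \ref{criterion} gives a positive answer for subgroups of $\Sp_\Omega(\Z)$ containing a transvection.

Section \ref{examples} illustrates these results. Section \ref{shears} contains the main step. As in \cite{SV}, we study three transvections at a time. We show that an integer point which is very close to the fixed plane of one of them has a non-trivial stabiliser in the group they generate. The proof is by counting. A free orbit would have dimension greater than one, by the parabolic phenomenon of Beardon \cite{Be}. On the other hand, it would have to lie mostly in an exceptional set whose dimension is close to one at most. To bound that set we use Kaufman's proof of the projection theorem \cite{Ka}, Furstenberg's method of passing to a regular piece of a set \cite{Fu}, and the local entropy averages of Hochman and Shmerkin \cite{HS}. We prove Theorem \ref{criterion} in Section \ref{criterionproof}, and Theorem \ref{main} with its corollaries in Section \ref{mainproof}. Part (c) is a ping-pong argument, as are the thinness results of \cite{BT} and \cite{FR}. Section \ref{remarks} says what remains open.

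\section{Arithmeticity in Illustrative Special Cases}\label{examples}

In this section we assume Theorems \ref{main} and \ref{criterion}. The direction $v$ of $C$ is a cyclic vector for both $A$ and $B$ \cite[Lemma 4.1]{SV}.

\subsection{A condition on $h$ alone}
For $n=4$ we have $h=cX^3+c'X^2+cX$. By Theorem \ref{main}(a), $\Gamma$ is arithmetic whenever $|c'|>c^2+1$.

\subsection{A condition on $f$ alone}\label{spiralexample}
Let $f=X^4-2X^3+4X^2-2X+1$. Its roots are $\lambda^{\pm1},\bar\lambda^{\pm1}$, where $\lambda+\lambda^{-1}=1+i$ and $|\lambda|>1$. If a power of $\lambda$ were real, then $\Q(\lambda)=\Q(i,\sqrt{2i-4})$ would contain a real quadratic field. The norm of $2i-4$ would then be a square, but it is $20$. Thus $A$ is spiral, and $\Gamma(f,g)$ is arithmetic for \emph{every} $g$.

\subsection{Cyclotomic examples}
Let $g$ be a product of cyclotomic polynomials, and let $m\geq2$ be the highest multiplicity of its roots. Let $B=SU$ be the Jordan decomposition. Then $U^kv$ is a polynomial in $k$ of degree $m-1$. Its leading coefficient $x$ is fixed by $U$, so no $S^jx$ is proportional to the cyclic vector $v$. The lines $\R S^jx$ all lie in $\Lambda$.

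The polynomial $\Omega(v,U^kv)$ is odd in $k$. So if $m$ is odd, then $\Omega(v,x)=0$, and $\Gamma(f,g)$ is arithmetic for every $f$. The same conclusion holds for $g=(X^2+1)^m$ with $m$ even. Indeed $S^{-1}=-S$ in that case, so $\Omega(v,SU^kv)$ is even in $k$ and $\Omega(v,Sx)=0$. Taking $f=(X-1)^{2m}$, we get arithmetic groups with maximally unipotent monodromy and $|c|=n$ in every even degree $n\geq4$. The case $n=4$ is due to Singh \cite{Si}.

\section{Three Shears}\label{shears}

\subsection{Statement}
Fix an integer $N\geq4$. For $i\in\Z/3$, let $S_i$ be the linear map of $\R^3$ which fixes the coordinate $y_i$, adds $Ny_i$ to $y_{i+1}$, and subtracts $Ny_i$ from $y_{i+2}$. The group $F=\langle S_1,S_2,S_3\rangle$ preserves $D=y_1+y_2+y_3$, and is normalised by the permutations of the coordinates.

On the plane $D=0$, let $Y_i$ be the set where $|y_i|$ is strictly the smallest of the three. If $y\in Y_j$ and $i\neq j$, no coordinate exceeds $2|y_i|$ in absolute value. Hence $S_i^ty\in Y_i$ for $t\neq0$. It follows that $F$ is free on $S_1,S_2,S_3$.

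\begin{proposition}\label{planar}
There are constants $D_0,\kappa$, depending on $N$, such that every $y\in\Z^3$ with trivial stabiliser in $F$ satisfies $|y_1+y_2+y_3|\leq\max(D_0,|y_1|^\kappa)$.
\end{proposition}

In this section, implied constants depend only on $N$ unless we say otherwise.

\subsection{Paths and slopes}
A \emph{path} with sum $D$ is a real sequence $z_{-1},z_0,\dots,z_k$ such that
\begin{equation}\label{path}
z_{j+1}=D-z_{j-1}-d_jz_j,
\end{equation}
where the \emph{digits} $d_j$ are integers congruent to $1$ modulo $N$. Put $P_j=(z_j,z_{j-1},D-z_j-z_{j-1})$. Then $P_{j+1}$ is obtained from $P_j$ by applying $S_1^{(d_j-1)/N}$ and permuting the coordinates.

\begin{lemma}\label{greedy}
Fix $k\geq1$. Suppose that $|z_{-1}|\leq D/2$, that $0<|z_0|\leq Z$, and that $D/Z$ is sufficiently large. Then the digits can be chosen so that $Z\leq z_1\leq\dots\leq z_k\ll Z$ and
\[|d_0|\asymp D/|z_0|,\qquad |d_j|\asymp D/Z\quad(1\leq j<k).\]
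With these digits held fixed, $z_k$ is a linear form $q(z_0+\omega z_{-1})+rD$, where $|q|\asymp|d_0\cdots d_{k-1}|$ and $|\omega|\asymp1/|d_0|$. The constants may depend on $k$.
\end{lemma}

\begin{proof}
Choose $z_1\in[Z,Z+N|z_0|)$, and then $z_{j+1}\in[z_j,(N+1)z_j)$. By \eqref{path}, $|d_jz_j|\asymp D$. Since all digits are large, the last assertion follows by induction on $k$.
\end{proof}

Let $F'=\langle S_2,S_3\rangle$.

\begin{lemma}\label{slopes}
There is $\eta\in(0,1)$ with the following property. For every large $T$ there is a set $E_T$ of at least $T^{1+\eta}$ coprime pairs $(q,r)$, with $0<r<q$ and $T/2\leq q\leq T$, such that each linear form $qy_2-r(y_2+y_3)$ is $(\gamma y)_2$ for some $\gamma\in F'$.
\end{lemma}

\begin{proof}
Composing $py_2-ry_3$ with $S_3^t$ or $S_2^{-t}$ changes $(p,r)$ into $(p,r+tNp)$ or $(p+tNr,r)$ respectively. Start from $(1,0)$, and apply these operations alternately with positive integers $t_1,t_2,\dots$. By Euclid's algorithm, different sequences give different coprime pairs. Moreover $q=p+r\leq\prod(1+t_jN)$.

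Since the harmonic series diverges, there are $s>1$ and $t_0$ with $\sum_{t\leq t_0}(1+tN)^{-s}\geq1$. By induction, $\gg T^s$ sequences have $\prod(1+t_jN)\leq T/(2N+2)$. Each can be prolonged by one term so that $q\in[T/2,T]$. Take $\eta<\min(1,s-1)$.
\end{proof}

\subsection{Rich strings}
Suppose that Proposition \ref{planar} fails for $\kappa=10/\eta$. Then there are points $y^0\in\Z^3$ with trivial stabiliser, with arbitrarily large sum $D>0$, and with $|y^0_1|<D^{\eta/10}$. The notation $o(\cdot)$ refers to $D\to\infty$. Put
\[m=\lceil1000/\eta\rceil,\quad M=m^2,\quad i_0=\lceil8M/\eta\rceil,\quad L_0=M^{i_0+1},\quad L=\lceil12L_0/\eta\rceil.\]
Let $R$ be the largest perfect $L_0$-th power with $R^{L+1}\leq D$, and let $Q=D/R\asymp R^L$. A \emph{scale} is one of the integers $\Delta=R^{M^{-i}}$ with $2\leq i\leq i_0+1$. To each scale we attach $T=\Delta^{M/4}$ and $U=T^{1+\eta/4}$. Then
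\begin{equation}\label{sizes}
R^{1/L_0}\leq\Delta,\qquad T^4=\Delta^M\leq R^{1/M},\qquad\Delta^{m+3}\leq T^{\eta/4}.
\end{equation}

Let $\mathcal X$ be the union of the $F$-orbits of the permutations of $y^0/Q$. This subset of $Q^{-1}\Z^3$ lies in the plane $y_1+y_2+y_3=R$. It is invariant under permutations, and $F$ acts freely on it. In particular no coordinate vanishes on $\mathcal X$.

A \emph{string of type $i$} is an orbit of $\langle S_i\rangle$ in $\mathcal X$, and its \emph{height} is $|y_i|$. Let $\nu$ be the number of strings of a given type with height at most $1$. It is finite, and does not depend on the type.

If $\gamma$ belongs to the pair $(q,r)$ of Lemma \ref{slopes}, then
\begin{equation}\label{value}
(\gamma S_1^ty)_2=Nqy_1\Big(t+\alpha-\frac rq\,\theta\Big),\qquad\alpha=\frac{y_2}{Ny_1},\quad\theta=\frac{R-y_1}{Ny_1}.
\end{equation}
For a suitable $t$, this is at most $Nq|y_1|$ in absolute value. Apply this to $y=y^0/Q$, using the lemma with $1/(N|y_1|)$ in place of $T$. Different pairs give different strings of type $2$, since $F$ is a free group acting freely. As $|y_1|\leq Q^{\eta/5-1}$, we obtain
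\begin{equation}\label{lower}
\nu\gg Q^{1+3\eta/5}.
\end{equation}

Now fix a scale. Call a real point $y$ with sum $R$ \emph{rich} if $0<|y_1|\leq T$ and, for at least $T^{\eta/2}$ pairs in $E_T$, the quantity \eqref{value} lies in $[-1,1]$ for some $t\in\Z$. This property is constant on strings of type $1$.

\begin{lemma}\label{rare}
At most $2T^{-\eta/2}\nu$ strings of type $1$ are rich.
\end{lemma}

\begin{proof}
Consider the graph whose vertices are the $\langle S_1\rangle$-orbits and the $F'$-orbits in $\mathcal X$, and whose edges are the points of $\mathcal X$. It is a forest, because $\langle S_1\rangle*F'$ acts freely.

On a rich string, two different pairs cannot use the same point $y$. Otherwise $|y_2|,|y_3|\leq2T$, and so $R\leq5T$. A rich string is therefore joined to at least $T^{\eta/2}$ orbits of $F'$, each containing a string of type $2$ and height at most $1$. There are at most $\nu$ such orbits. A finite forest has no more edges than vertices, so the number $k$ of rich strings satisfies $kT^{\eta/2}\leq k+\nu$.
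\end{proof}

In contrast, most \emph{real} points of small height are rich. Write $\|\cdot\|$ for the distance to the nearest integer.

\begin{lemma}\label{phases}
Let $\alpha\in\R$, and let $I$ be an interval of length at least $T^2$. For all $\theta\in I$ outside a set of measure at most $T^{-\eta/2}|I|$, at least $T^{\eta/2}$ pairs in $E_T$ satisfy $\|\alpha-r\theta/q\|\leq1/U$.
\end{lemma}

\begin{proof}
Let $\psi$ be Selberg's minorant, of degree $\lfloor U\rfloor$, for the indicator function of $\|x\|\leq1/U$ \cite[Chapter 1]{Mo}. Its mean is at least $1/U$, and its Fourier coefficients are $O(1/U)$. The number of pairs in question is at least
\[\Psi(\theta)=\sum_{(q,r)\in E_T}\psi(\alpha-r\theta/q).\]
The constant term of $\Psi$ is $\Psi_0\geq|E_T|/U\geq T^{3\eta/4}$. The other frequencies are the numbers $kr/q$ with $0<|k|\leq U$, and distinct ones differ by at least $T^{-2}$. By the mean value theorem for separated frequencies \cite[Chapter 7]{Mo}, the mean of $|\Psi-\Psi_0|^2$ on $I$ is $O(U^{-2})$ times the number of solutions of $kr/q=k'r'/q'$.

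Given $q,r,k$, the integer $q'$ is a multiple of $q/\gcd(k,q)$, so it has at most $2\gcd(k,q)$ values. Then $k'r'$ is determined, which leaves $T^{o(1)}$ choices. Summing over $k$, we find at most $|E_T|\,U\,T^{o(1)}$ solutions. So the mean square is at most $T^{o(1)}\Psi_0$, and Chebyshev's inequality gives the lemma.
\end{proof}

\subsection{Leading a point to a rich string}
Consider the pairs $(a,b)$ with $|a|\leq1$ and $1\leq b\leq N+1$. We draw them in the plane with coordinates $(a,Rb)$. Such a pair is \emph{good} if, for some scale $\Delta$, there is a path with sum $R$ which starts at $z_{-1}=a$, $z_0=b$ and satisfies:
\begin{enumerate}
\item[(i)] $m+2\leq k\leq K_0$, and $2\leq|d_j|\leq K_0\Delta$ for $1\leq j\leq m$;
\item[(ii)] $|z_{m+1}|\geq1$, and $|z_j|\leq K_0|z_{j+1}|$ for $m+1\leq j<k$;
\item[(iii)] $P_k$ is rich.
\end{enumerate}
Here $K_0$ depends only on $N$, and is large enough for the construction in Lemma \ref{bad}.

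\begin{lemma}\label{good}
The number of good pairs with $P_0\in\mathcal X$ is $o(\nu)$.
\end{lemma}

\begin{proof}
All the $P_j$ lie in $\mathcal X$. Fix $\Delta$, $k$, the digits $d_1,\dots,d_m$, and the string of type $1$ through $P_k$. By Lemma \ref{rare} and \eqref{sizes}, there are $O(\Delta^mT^{-\eta/2}\nu)=o(\nu)$ ways to do this.

The string determines $z_k$, and $z_{k-1}$ modulo $Nz_k$. Also $z_j$ and $z_{j+1}$ determine $z_{j-1}$ modulo $Nz_j$. By (ii), there are $O(1)$ choices for $z_k,\dots,z_{m+1}$, and each determines $z_m$ modulo $Nz_{m+1}$. Running \eqref{path} backwards expresses $b$ as an affine function of $z_m$, with a non-zero integer coefficient. Since $|z_{m+1}|\geq1$ and $b$ is bounded, there are $O(1)$ choices for $z_m$. Finally $a$ is determined modulo $Nb$.
\end{proof}

\begin{lemma}\label{bad}
Let $\mathcal B$ be the set of pairs which are not good. Divide a square of side $\rho\in[R^{-L},R^{-L_0}]$ into $R^2$ equal squares. Then $\mathcal B$ meets at most $R^{1+\eta/4}$ of them.
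\end{lemma}

\begin{proof}
Suppose not. We shall find a good point in $\mathcal B$.

\emph{Step 1: a regular piece of $\mathcal B$.}
For $i\geq0$ put $R_i=R^{M^{-i}}$. Subdivide the given square $M^i$ times in succession, each time dividing the sides by $R_i$. Let $R_i^{s_i}$ be the largest number of children meeting $\mathcal B$ that any square of this tree has. Then
\[1+\eta/4<s_0\leq s_1\leq\dots\leq2.\]
Hence $s_{i+1}\leq s_i+\eta/(8M)$ for some $1\leq i\leq i_0$. Put $\Delta=R_{i+1}$, and let $\mathcal S$ be a square at which $s_i$ is attained. Its side $\rho'$ lies in $[R^{-L-1},R^{-L_0}]$.

Subdividing $\mathcal S$ by the ratio $\Delta$, and keeping the squares which meet $\mathcal B$, gives a tree of depth $M$ with $\Delta^{Ms_i}$ leaves. Each vertex has at most $W=\Delta^{s_{i+1}}$ children. By induction on the depth, such a tree has at most $M\Delta W^{M-1}$ leaves, unless it has a subtree of full depth in which every non-terminal vertex has exactly $\Delta$ children. But
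\[M\Delta W^{M-1}\leq M\Delta^{-\eta/8}\Delta^{Ms_i}<\Delta^{Ms_i}.\]
So such a subtree exists. Choose a point of $\mathcal B$ in each of its leaves, and let $\mathcal B'$ be the resulting set. Fix a base point $(a_0,b_0)\in\mathcal B'$.

\emph{Step 2: a large projection.}
Write $\pi_\sigma(a,b)=a+\sigma Rb$, and let
\[I_0=\{(1-s)/b_0:\ 1/\Delta\leq s\leq2/\Delta\}.\]
We claim that there is $\sigma\in I_0$ with the following property. Whenever $|\sigma'-\sigma|\leq\Delta^{-m}$, the set $\pi_{\sigma'}(\mathcal B')$ meets at least $\Delta^{M-4m}$ intervals of a grid of mesh $\rho'\Delta^{-M}$.

Rescale $\mathcal S$ to the unit square. Put $J=\Delta^m$, and let $\xi$ be the uniform probability measure on $\mathcal B'$. Write $\Ent_j$ for entropy with respect to intervals of length $J^{-j}$, and $\xi_S$ for $\xi$ conditioned on a square $S$. The chain rule, and the fact that conditioning does not increase entropy, give
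\begin{equation}\label{entropy}
\Ent_m(\pi_{\sigma'}\xi)\geq\sum_{j=0}^{m-1}\sum_S\xi(S)\,\Ent_{j+1}(\pi_{\sigma}\xi_S)-O(m),
\end{equation}
where $S$ runs over the grid squares of side $J^{-j}$. Here we have used that $\pi_{\sigma'}(S)$ meets $O(1)$ intervals of length $J^{-j}$, and that $\pi_{\sigma'}-\pi_\sigma$ varies by at most $J^{-j-1}$ on $S$.

Rescale $S$ in turn to the unit square. Then $\xi_S$ gives mass $O(\Delta r)$ to every square of side $r\geq1/J$. For two points at distance $r$, the proportion of $\sigma\in I_0$ for which their projections are within $1/J$ is $O(\Delta/(Jr))$. So two independent $\xi_S$-random points project to the same interval of length $1/J$ with probability $O(\Delta^2J^{-1}\log J)$, on average over $\sigma$. By Jensen's inequality, the average over $\sigma$ of $\Ent_{j+1}(\pi_\sigma\xi_S)$ is at least $\log J-3\log\Delta$. Hence for some $\sigma$ the right side of \eqref{entropy} is at least $(M-4m)\log\Delta$. This proves the claim.

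\emph{Step 3: a path which realises this projection.}
We choose one sequence of digits for all of $\mathcal B'$, so that each $z_j$ is an affine function of $(a,Rb)$. Write $\sigma=(1-s)/b_0$.

First apply Lemma \ref{greedy} for $m$ steps to the auxiliary initial values $(z_0,z_1)=(0,sR)$, with $Z=sR$. This gives digits $d_1,\dots,d_m$ of size $\asymp\Delta$, and a linear form
\[z_{m+1}=q(z_1+\omega z_0-s'R),\qquad|q|\asymp\Delta^m,\quad|\omega|\leq1.\]
Its value at $(0,sR)$ is $O(R/\Delta)$, so $s'-s=O(\Delta^{-m-1})$.

Next choose $d_0$ so that, at the base point, $z_1+\omega z_0-s'R$ lies in $[1,1+Nb_0)$. Then $d_0/R=\sigma+O(\Delta^{-m-1})$. At the base point we have $|z_{m+1}|\asymp\Delta^m$. Comparing with the auxiliary path, we also have $z_m=O(R/\Delta)$. The linear part of $z_{m+1}$ is $-q\pi_{\sigma''}$ with $\sigma''=(d_0-\omega)/R$, and that of $z_m$ has norm $O(\Delta^{m-1})$.

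Finally put $Z_0=\Delta^{m+1}$. Let $l$ be the least integer with $(R/Z_0)^{l+1}\geq T^2/\rho'$, and define $Z$ by
\[(R/Z)^{l+1}=T^2/\rho'.\]
Then $L_0\leq l+1\ll1$, and $Z_0\leq Z\leq Z_0R^{1/(l+1)}\leq\Delta^{m+2}$. Apply Lemma \ref{greedy} for $l$ steps to the values of $(z_m,z_{m+1})$ at the base point, with this $Z$. Put $k=m+1+l$. The linear part of $z_k$ is then $\lambda\pi_{\sigma'}$, where
\[\sigma'-\sigma=O(\Delta^{-m-1}),\qquad|\lambda|\asymp R(R/Z)^{l-1}=\frac{Z^2T^2}{R\rho'}.\]
The linear parts of $z_{m+1},\dots,z_{k-1}$ are $O(|\lambda|)$. So $z_{m+1},\dots,z_k$ all vary by $O(Z^2T^2/R)=o(1/U)$ on $\mathcal S$. Therefore (i) and (ii) hold on $\mathcal B'$, and $z_k\asymp Z$ there.

\emph{Step 4: a rich endpoint.}
Let $\alpha,\theta$ be the quantities \eqref{value} for $y=P_k$. On $\mathcal S$, the function $\alpha$ is within $1/U$ of its value $\alpha_0$ at the base point. Since $|d\theta/dz_k|\asymp R/Z^2$, we have
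\[|\theta(x)-\theta(x')|\asymp T^2\,|\pi_{\sigma'}(x)-\pi_{\sigma'}(x')|/\rho'\qquad(x,x'\in\mathcal S).\]
So $\theta(\mathcal B')$ lies in an interval of length $O(T^2)$. By Step 2 it contains $\gg T^{4-16/m}$ points at mutual distances $\gg T^{-2}$. It therefore meets $\gg UT^{2-16/m}$ intervals of a grid of mesh $1/U$.

Only $O(UT^{2-\eta/2})$ of these intervals can lie inside the exceptional set of Lemma \ref{phases} for $\alpha_0$, and $16/m<\eta/2$. Hence at some point of $\mathcal B'$, at least $T^{\eta/2}$ pairs satisfy $\|\alpha-r\theta/q\|\leq3/U$. By \eqref{sizes} we have $3NTz_k/U\leq1$. So $P_k$ is rich by \eqref{value}, and this point of $\mathcal B$ is good.
\end{proof}

\subsection{Proof of Proposition \ref{planar}}
Each string of type $1$ and height at most $1$ contains a point $(a,b,R-a-b)$ with $1\leq b\leq N+1$. So at least $\nu$ of our pairs $(a,b)$ have $P_0\in\mathcal X$. By Lemma \ref{good}, only $o(\nu)$ of them are good.

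The region of all pairs is covered by $O(R^{1+2L_0})$ squares of side $R^{-L_0}$. By repeated use of Lemma \ref{bad}, the set $\mathcal B$ is covered by
\[O\big(R^{1+2L_0+(1+\eta/4)L}\big)=O(Q^{1+\eta/2})\]
squares of side $R^{-L}$. Each of these contains $O(1)$ pairs with $a,b\in Q^{-1}\Z$. By \eqref{lower}, only $o(\nu)$ of our pairs lie in $\mathcal B$. This is a contradiction. \qed

\section{Proof of Theorem \ref{criterion}}\label{criterionproof}

\subsection{Vanishing cycles}
Let $\Gamma$ be as in the theorem, and put $V=\Q^n$. Write $C_w(x)=x+\Omega(w,x)w$. After multiplying $\Omega$ by a rational number, we may assume that the given transvection is $C=C_v$. We call the elements of $\Gamma v$ \emph{cycles}. They span a lattice in $V$, and proportional cycles agree up to sign. For cycles $w,w'$, the trace of $C_wC_{w'}$ is $n-\Omega(w,w')^2$, so $\Omega(w,w')$ is an integer.

We use the following result of \cite[Lemma 1]{BDN1}, which rests on \cite[Theorem 1.2]{SV} and \cite{Ve}: \emph{a Zariski dense subgroup of $\Sp_\Omega(\Z)$, $n\geq4$, has finite index if it contains two transvections whose directions are linearly independent and orthogonal.}

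From here until the end of \S\ref{expansion}, we assume that $\Gamma$ is \emph{thin}. Then $\Omega(w,w')\neq0$ for all cycles with $w'\neq\pm w$. Fix a Euclidean norm. Define the \emph{level} of a cycle $w\neq\pm v$ by
\[\ell(w)=|v\wedge w|\,/\,|\Omega(v,w)|.\]
Our aim is to show that the level is bounded. Implied constants may now depend on $\Gamma$.

\begin{lemma}\label{proper}
For each $q\neq0$, the cycles $w$ with $\Omega(v,w)=q$ form finitely many $\langle C\rangle$-orbits. If $\gamma\in\Gamma$ fixes a cycle $\xi$, then $(\gamma^k-1)V\subset\Q\xi$ for some $k\geq1$.
\end{lemma}

\begin{proof}
Suppose that two such cycles $w,w'$ are congruent modulo $q^2$ in the lattice of cycles. Then $\Omega(w,C^tw')=\Omega(w,w')-tq^2$ vanishes for some integer $t$, and so $C^tw'=w$. This proves the first assertion.

For the second we may take $\xi=v$. Then $\gamma$ permutes each of these finite sets of orbits. So a power of $\gamma$ acts trivially, modulo $v$, on a basis of $V$ consisting of cycles.
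\end{proof}

Let $w_1=v,w_2,w_3$ be linearly independent cycles, with span $W$. Put
\[c_i=\Omega(w_{i+1},w_{i+2}),\qquad e=\sum c_iw_i,\qquad y_i(x)=c_i\,\Omega(w_i,x).\]
Then $W\cap W^\perp=\Q e$, and $\sum y_i(x)=\Omega(e,x)$. Take $N=4|c_1c_2c_3|$, and send $S_i$ to the power of $C_{w_i}$ with exponent $-Nc_i/(c_{i+1}c_{i+2})$. This defines a homomorphism $F\to\Gamma$. A direct calculation shows that the surjection $y:V\to\Q^3$ is equivariant.

\begin{lemma}\label{free}
If $\xi$ is a cycle with $\Omega(e,\xi)\neq0$, then $y(\xi)\in\Z^3$ has trivial stabiliser in $F$.
\end{lemma}

\begin{proof}
Let $\phi\in F$ fix $y(\xi)$, and let $\gamma\in\Gamma$ be its image. Then $(\gamma-1)V\subset W$ and $\gamma e=e$. Since $\gamma\xi-\xi$ also lies in $W^\perp$, we have $\gamma^k\xi=\xi+kte$ for some $t$ and all $k$. These cycles all have the same pairing with $v$, and $e\notin\Q v$. By Lemma \ref{proper}, $t=0$.

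By the same lemma, $(\gamma^k-1)V\subset\Q\xi\cap W=0$ for some $k\geq1$. Thus $\phi^k=1$, and so $\phi=1$.
\end{proof}

Fix a basis $v,w_2,\dots,w_n$ of cycles, and let $e_j$ be the vector $e$ for the triple $v,w_2,w_j$. Then $v,e_3,\dots,e_n$ is a basis of $v^\perp$, so
\begin{equation}\label{norm}
|v\wedge x|\asymp|\Omega(v,x)|+\sum_j|\Omega(e_j,x)|.
\end{equation}
Proposition \ref{planar} and Lemma \ref{free} now give a constant $\kappa$ such that
\begin{equation}\label{power}
|v\wedge\xi|\ll|\Omega(v,\xi)|^\kappa\qquad\text{for all cycles }\xi\neq\pm v.
\end{equation}

\subsection{The level grows slowly}

\begin{lemma}\label{slow}
For every $\e>0$, we have $\ell(\gamma v)\leq\|\gamma\|^\e$ whenever $\gamma v\neq\pm v$ and the operator norm $\|\gamma\|$ is sufficiently large.
\end{lemma}

\begin{proof}
Suppose that $\xi=\gamma v$ violates this, with $\|\gamma\|$ arbitrarily large. By \eqref{norm}, for one of our triples the point $y=y(\xi)$ has sum $D$ with $|D|\gg\|\gamma\|^\e|y_1|$. Changing the sign of $y$ if necessary, let $D>0$.

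Take $z_0=y_1$ and $z_{-1}=y_2+tNy_1$, with $t$ chosen so that $|z_{-1}|\leq N|y_1|$. Apply Lemma \ref{greedy} with $Z=|y_1|$, for a fixed number $k$ of steps. The resulting linear form $z_k$ is a coordinate of $\phi y$ for some $\phi\in F$. It therefore equals $\pm c_i\Omega(w,\cdot)$ for some $i$ and some cycle $w\in W$. In the coordinates $y_1,y_2,D$, its coefficient of $y_2$ has size $\asymp(D/|y_1|)^{k-1}$. Hence
\[|w|\gg\|\gamma\|^{\e(k-1)},\qquad|\Omega(w,\xi)|\ll|y_1|\ll\|\gamma\|.\]
Contracting $\xi\wedge w$ with $\Omega(e,\cdot)$ gives $\pm Dw$, so $|\xi\wedge w|\gg|w|$. The cycle $\xi'=\gamma^{-1}w$ therefore satisfies
\[|v\wedge\xi'|\gg\|\gamma\|^{\e(k-1)-2},\qquad|\Omega(v,\xi')|\ll\|\gamma\|.\]
For large $k$ this contradicts \eqref{power}.
\end{proof}

\subsection{The level is bounded}\label{expansion}

\begin{lemma}\label{expand}
Suppose that the level is unbounded. Then for any linearly independent $x,y\in\R^n$, the ratio $|\gamma x\wedge\gamma y|/|\gamma x|^2$ is unbounded on $\Gamma$.
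\end{lemma}

\begin{proof}
Suppose that the ratio is at most $K_1$ on $\Gamma$. Let $\Sigma$ be a finite symmetric generating set containing $1$. Call the cycles $\gamma v$ and $\gamma sv$ \emph{adjacent}, for $\gamma\in\Gamma$ and $s\in\Sigma$. This makes the cycles into a connected graph on which $\Gamma$ acts. Put $u(w)=\Omega(w,y)/\Omega(w,x)$ whenever the denominator is non-zero.

\emph{Step 1.} Let $w$ be a cycle with $\Omega(w,x)=0$. Then $C_w^t$ fixes $x$, and adds $t\,\Omega(w,y)\,x\wedge w$ to $x\wedge y$. So either $\Omega(w,y)=0$, or $w$ is proportional to $x$.

We claim also that there is a constant $K_2$ such that $|u(w)-u(w')|\leq K_2$ for adjacent cycles at which $u$ is defined. Translating by $\Gamma$, we may assume that $w,w'\in\Sigma v$. We may rescale $x$ and $y$ together, and subtract a multiple of $x$ from $y$. So assume that $|x|=1$ and $|y|\leq K_1$. It now suffices to bound $u(w)$.

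Put $r=|x\wedge w|$. The vectors $C_w^tx$ lie on a line at distance $\asymp r$ from the origin, with spacing $O(r)$. So two of them, $x_1$ and $x_2$, satisfy $|x_i|\ll r$ and $|x_1\wedge x_2|\gg r^2$. The vector $y'=y-u(w)x$ is fixed by $C_w$, so $|x_i\wedge y'|\leq K_1|x_i|^2\ll r^2$. Hence $|y'|\ll r\ll1$, and $|u(w)|\leq|y|+|y'|\ll1$. This proves the claim.

\emph{Step 2.} Suppose that $\Omega(v,x)\neq0$. Normalise the pair so that $\Omega(v,x)=1$ and $\Omega(v,y)=0$. For a cycle $w\neq\pm v$, put
\[\bar w=w/\Omega(v,w),\qquad\alpha(w)=\Omega(\bar w,x),\qquad\beta(w)=\Omega(\bar w,y).\]
Then $u(\pm v)=0$, and $u(C^tw)=\beta(w)/(\alpha(w)+t)$. By Step 1 there is a constant $K_3$ such that $|\beta(w)|\leq K_3$ whenever $\alpha(w)\in\Z$.

Suppose that $|\beta(w)|>K_2+K_3$, and let $w'$ be adjacent to $w$. For the two integers $t$ on either side of $-\alpha(w)$, the values $u(C^tw)$ have opposite signs and exceed $K_2+K_3$ in absolute value. Compare them with $u(C^tw')$. We see that $w'\neq\pm v$, that $\alpha(w')\notin\Z$, and that $u(C^tw')$ changes sign between the same two integers. Therefore
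\begin{equation}\label{floor}
\lfloor\alpha(w')\rfloor=\lfloor\alpha(w)\rfloor.
\end{equation}

\emph{Step 3.} Choose cycles $\xi_j$ with $\ell(\xi_j)\to\infty$. We may assume that the direction of $\bar\xi_j$ in $\R^n/\R v$ tends to that of a non-zero vector $p\in v^\perp/\R v$.

Consider the $\gamma$ for which $\Omega(v,\gamma x)\neq0$ and the normalisation $(x_\gamma,y_\gamma)$ of $(\gamma x,\gamma y)$ has $\Omega(p,y_\gamma)\neq0$. By Witt's theorem this is a non-empty Zariski open condition in $\Sp_\Omega$. So there are finitely many such $\gamma\in\Gamma$ whose vectors $x_\gamma$ affinely span the hyperplane $\Omega(v,\cdot)=1$. Let $\alpha_i,\beta_i$ be the corresponding functions. The differences $\alpha_i-\alpha_1$ determine $\bar w$ modulo $v$, linearly.

Fix a large $j$. Let $\mathcal Y$ be the set of cycles $w\neq\pm v$ with $\lfloor\alpha_i(w)\rfloor=\lfloor\alpha_i(\xi_j)\rfloor$ for all $i$. For $w\in\mathcal Y$, the vector $\bar w$ is within $O(1)$ of $\bar\xi_j$ modulo $v$. So all the $|\beta_i(w)|$ are large. By \eqref{floor}, every cycle adjacent to $w$ lies in $\mathcal Y$. But $\xi_j\in\mathcal Y$, $v\notin\mathcal Y$, and the graph is connected. This is a contradiction.
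\end{proof}

\begin{proposition}\label{bounded}
If $\Gamma$ is thin, then the level is bounded.
\end{proposition}

\begin{proof}
Suppose not. The ratio $|x\wedge y|/|x|^2$ is the length of a tangent vector to $\PP(\R^n)$. By Lemma \ref{expand} and the compactness of the unit tangent bundle, there is a finite subset of $\Gamma$ such that every tangent vector is at least doubled in length by one of its elements.

Fix $y\in v^\perp\setminus\R v$. By iteration we get $\gamma_k\in\Gamma$ with $\log\|\gamma_k\|\ll k$ and $|\gamma_ky|\gg2^k|\gamma_kv|$. Some cycle $w$ in our fixed basis satisfies $|\Omega(w,\gamma_ky)|\gg|\gamma_ky|$. Then $\xi=\gamma_k^{-1}w$ satisfies
\[|v\wedge\xi|\gg|\Omega(\xi,y)|\gg2^k|\Omega(\xi,v)|.\]
Thus $\ell(\xi)\gg2^k$, while $\xi=\gamma v$ with $\log\|\gamma\|\ll k$. This contradicts Lemma \ref{slow}.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
Proposition \ref{bounded} shows that (4) implies (1). Clearly (3) implies (4).

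Assume (2). The pair $\lambda,\bar\lambda$ has absolute value greater than $1$, so the corresponding real plane $E$ is isotropic. Some cycle has a non-zero component in $E$, and the spiral element acts on $\PP(E)$ as an irrational rotation. Hence $\PP(E)\subset\Lambda$. An isotropic plane contains a line other than $\R v$ which is orthogonal to $v$. So (4) holds.

Assume (1). For each non-zero $w\in V$, a power of $C_w$ lies in $\Gamma$, and hence $\R w\in\Lambda$. This gives (3). An element of $\mathrm{SL}_2(\Z[i])$ of trace $1+i$ acts on $\Q(i)^2$, preserving the rational symplectic form $\mathrm{tr}\circ\det$. It is spiral, by \S\ref{spiralexample}. Identify $\Q(i)^2$ with a non-degenerate subspace of $V$, and extend this element by the identity. Some power of it lies in $\Gamma$, which gives (2). \qed

\section{Proof of Theorem \ref{main}}\label{mainproof}

Let $\Gamma=\Gamma(f,g)$, with $C=C_v$ as above, and put $a_k=\Omega(v,A^kv)$. Since $B=A+(Av)\,\Omega(v,\cdot)$, comparing characteristic polynomials gives
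\begin{equation}\label{series}
\frac{h(X)}{f(X)}=\Omega\big(v,(X-A)^{-1}Av\big)=\sum_{k\geq1}a_kX^{-k}.
\end{equation}
In particular $a_1=c$ and $a_2=\mu c^2$.

\subsection{Part (a)}
Suppose that $\Gamma$ is thin, and that $h(\zeta)=0$ with $|\zeta|>|c|$. Then $f(\zeta)\neq0$. Put $\phi(x)=\Omega(v,(A-\zeta)^{-1}x)$, so that
\[\phi(Ax)=\zeta\phi(x)+\Omega(v,x).\]
By \eqref{series} we have $\phi(Av)=0$, and hence $\phi(v)=0$.

Define cycles by $x_0=Av$ and $x_{j+1}=AC^{t_j}x_j$, and put $q_j=\Omega(v,x_j)$. Then $q_{j+1}=\Omega(v,Ax_j)+t_jcq_j$. As long as $q_j\neq0$, we can choose $t_j$ so that $|q_{j+1}|\leq|cq_j|/2$. Also $\phi(x_{j+1})=\zeta\phi(x_j)+q_j$. So for $j\geq1$,
\[|\phi(x_j)|\geq|c|\,|\zeta|^{j-1}\Big(1-\sum_{i\geq1}\Big|\frac c{2\zeta}\Big|^i\Big)\gg|\zeta|^j.\]
Thus $x_j\neq\pm v$, so $q_j\neq0$ and the construction never stops. Since $|\phi(x)|\ll|v\wedge x|$, we get $\ell(x_j)\gg2^j$. This contradicts Proposition \ref{bounded}.

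\subsection{Part (b)}

\begin{lemma}\label{limit}
Let $P=X^d+\phi_2X^{d-2}+\dots+\phi_d$ be a real polynomial with $d\geq2$ and $\phi_d\neq0$. Then some product of companion matrices of the polynomials $P-tX^{d-1}$, $t\in\R$, is spiral.
\end{lemma}

\begin{proof}
Up to transposition, a product of $j$ such matrices is the period map of a recurrence
\[q_{i+1}=t_iq_i-\phi_2q_{i-1}-\dots-\phi_dq_{i+1-d},\]
in which $t_i$ has period $j$. If $d=2$, take $j=2$. The period map has determinant $\phi_2^2$ and trace $t_0t_1-2\phi_2$, so it can be made spiral.

Let $d\geq3$, and take $j=d-1$. First let $t_0=0$. Consider the solution with $q_1=1$ and $q_0=\dots=q_{2-d}=0$. Choose $t_1,\dots,t_{j-1}$ so that $q_1=\dots=q_{j-1}=1$ and $q_j=\delta$, where $\delta$ is a parameter. Running the recurrence backwards gives $q_{-j}=-1/\phi_d\neq0$. The period map $W$ is invertible, so the $q_{pj}$ cannot vanish for all $p\geq1$. Let $p\geq2$ be the least integer such that $q_{pj}$ has a non-zero value $\chi$ at $\delta=0$.

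Changing $t_0$ to $s$ is a rank one perturbation of $W$. The new characteristic polynomial is
\[\det(Y-W)\Big(1-s\sum_{i\geq1}q_{ij}Y^{-i}\Big).\]
Put $s=-\lambda^p/\chi$, $\delta=\e\lambda/s$ and $Y=\lambda X$, and let $\lambda\to\infty$. For $1<i<p$ we have $q_{ij}=O(\delta)$. So this polynomial, divided by $\lambda^d$, tends to $X^{d-p}(X^p-\e X^{p-1}+1)$.

For small $\e>0$, the non-zero roots of the limit are $\omega+\e/p+O(\e^2)$, where $\omega^p=-1$. The largest are the two simple roots near $e^{\pm i\pi/p}$, and their argument varies with $\e$. So for large $\lambda$ and suitable $\e$, the period map is spiral.
\end{proof}

Suppose that (b) is false. Then there is a sequence of thin reduced pairs of degree $n$ with $r/|c|\to\infty$, where $r$ is the largest absolute value of a root of $f$. By (a), the roots of $h$ are at most $|c|$ in absolute value. Hence $c'=O(c^2)$, and $f_1=c'/c-\mu c=O(c)$.

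Along a subsequence, $r^{-n}f(rX)$ tends to $X^{n-d}P(X)$, where $P(0)\neq0$. The polynomial $P$ has a root of absolute value $1$, and its roots sum to zero. So it is as in Lemma \ref{limit}. Given $t\in\R$, choose integers $k$ with $kc/r\to t$. Then
\[r^{-n}(f-kh)(rX)\longrightarrow X^{n-d}\big(P(X)-tX^{d-1}\big).\]
Conjugate by a diagonal matrix which depends only on $r$, and divide by $r$. This turns $AC^k$ into the companion matrix of the left side.

Products of the limiting matrices have the same non-zero eigenvalues as the corresponding products in Lemma \ref{limit}, since they define the same recurrence. So $\Gamma$ contains elements which, after these rescalings, tend to a spiral matrix. Eventually their largest eigenvalues are a simple pair $\lambda,\bar\lambda$. The number $\lambda/\bar\lambda$ has degree at most $n^2$, and only finitely many roots of unity have such a degree. So these elements are eventually spiral. This contradicts Theorem \ref{criterion}.

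\subsection{Part (c)}
Here $o(1)$ refers to $\e\to0$, with $n$ and $\delta$ fixed. The non-zero roots of $h$ have product $1$, so $|c|\geq1/\e$. The sum of the roots of $f$, minus the sum of the roots of $h$, is $\mu c$. So the largest root $\lambda$ of $f$ is real, and $\lambda=\mu c(1+o(1))$. Expanding \eqref{series}, we get
\[a_k=c\lambda^{k-1}(1+o(1)),\qquad\text{uniformly in }k\geq1.\]
Put $w_i=A^iv$ and $\Omega_{ij}=\Omega(w_i,w_j)=a_{j-i}$. For distinct $i,j,k$, it follows that
\begin{equation}\label{ratios}
\frac{\Omega_{ij}}{\Omega_{ik}\Omega_{kj}}=
\begin{cases}\mathrm{sign}(j-i)\,\mu\,(1+o(1))&\text{if $k$ lies between $i$ and $j$,}\\ o(1)&\text{otherwise.}\end{cases}
\end{equation}

Let $Y_j$ be the set of $x\in V$ for which the numbers $r_i=\Omega(w_i,x)/\Omega_{ij}$, $i\neq j$, are non-zero and satisfy:
\begin{itemize}
\item $|r_i/r_{i'}|\leq4$ and $|\Omega(w_j,x)|\leq4|r_i|$, for all $i,i'\neq j$;
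\item $|r_i/r_{i'}-1|\leq\delta$, if $i$ and $i'$ lie on the same side of $j$.
\end{itemize}
Then $w_j\in Y_j$. We claim that $C_{w_k}^tY_j\subset Y_k$ for $k\neq j$ and $t\neq0$.

Let $x\in Y_j$. The numbers attached to $C_{w_k}^tx$ and the index $k$ are
\[r_i'=\Omega(w_k,x)(t+\tau_i),\qquad\tau_i=\frac{\Omega(w_i,x)}{\Omega(w_k,x)\,\Omega_{ik}}.\]
For $i\neq j$, the number $\tau_i$ is $r_i/r_k$ times \eqref{ratios}. Also $\tau_j=O(c^{-2})$. So $\tau_i=o(1)$ on the side of $k$ which contains $j$. On the other side we have $|\tau_i|\leq(1-\delta)/2$ and $|\tau_i/\tau_{i'}-1|\leq\delta+o(1)$. Hence on that side
\[|r_i'/r_{i'}'-1|\leq\frac{1-\delta}{1+\delta}\,(\delta+o(1))\leq\delta.\]
The remaining conditions follow from $|t+\tau_i|\geq1/2$ and $|\tau_i|\leq1/2$. This proves the claim.

Every cycle is obtained from some $w_j$ by a reduced word in the $C_{w_k}$, whose first letter to be applied is not a power of $C_{w_j}$. By the claim, if this word is non-empty, the cycle has non-zero pairing with every $w_i$. So $v$ is the only cycle orthogonal to $v$, and no non-trivial reduced word in $A$ and $C$ is the identity. An arithmetic group contains an element which moves $v$ to an independent vector inside a Lagrangian subspace through $v$. Hence $\Gamma$ is thin. \qed

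\subsection{Proof of the corollaries}
By (a) and (b), the coefficients of a thin reduced pair are bounded in terms of $n$ and $c$. This gives Corollary \ref{finite}.

In Corollary \ref{threshold}, the polynomials $f,g$ are coprime with probability $1-O(1/H)$. The reduced pair is $(f-th,g-th)$, where $t=-(c'-cf_1)/c^2+O(1)$. Fix a small $\delta>0$.

Suppose that $|c|=o(H^{2/3})$. With probability $1-O(\delta)-o(1)$, we have $|c'|\geq\delta H$ and $|c'-cf_1|\geq\delta|c|H$. The coefficient $f_2-tc'$ of $f-th$ then has absolute value $\gg\delta^2H^2/|c|$. Its ratio to $c^2$ tends to infinity, so (b) applies.

Suppose that $|c|H^{-2/3}\to\infty$. Then $t=O(H/|c|)$. The coefficient of $X^{n-1}$ in $f-th$ is $O(c)$, and the later coefficients are $O(H^2/|c|)=o(c^2)$. So all but one of its roots are $o(c)$. The coefficients of $h/c$ are $o(c)$, so the roots of $h$ are $o(c)$ as well. As $f_1$ varies, $\mu$ moves in steps of $1/c$. So the reduced pair has $\delta\leq|\mu|\leq\frac12-\delta$ with probability $1-O(\delta)-o(1)$, and (c) applies.

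Letting $\delta\to0$ completes the proof. \qed

\section{Remarks}\label{remarks}

\begin{remark}
Theorem \ref{criterion} characterises arithmeticity for all pairs $f,g$, and a single spiral word certifies it. The theorem gives no algorithm that certifies thinness, and no closed list of the thin cyclotomic pairs in all degrees. Theorem \ref{main} leaves undecided the pairs for which the relevant roots lie between $\e|c|$ and $K|c|$, and those with smaller roots for which $\mu$ is close to $0$ or $\pm1/2$. The constant $K$ comes from a compactness argument, and we have not computed it.
\end{remark}

\begin{remark}
Finite generation is used only in Lemma \ref{expand}. Some such hypothesis is to be expected in conditions (3) and (4), since Dey and Hurtado \cite{DH} construct infinitely generated subgroups of lattices with infinite index and full limit set.
\end{remark}

\begin{remark}
The argument needs all integer powers of a transvection, notably in Lemma \ref{slopes}. It does not apply to orthogonal hypergeometric groups, where $A^{-1}B$ is a reflection.
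\end{remark}

\end{document}
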